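\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\K{\mathcal{K}}
\def\Var{\textup{Var}}
\def\Cov{\textup{Cov}}
\def\Inf{\textup{Inf}}
\def\Ind{\mathbf{1}}
\def\eps{\varepsilon}

\title{On the Harris criterion for percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Declare each edge of $\Z^d$ open with probability $p$, and let $\kappa(p)$ denote the mean number of open clusters per vertex. It has long been predicted that $\kappa$ is twice differentiable at the critical point, which by the Harris criterion is the condition for disorder to be irrelevant. Kesten confirmed this for $d=2$, and in 1987 Aizenman, Kesten and Newman showed that $\kappa$ is once differentiable in all dimensions. In this paper we prove the prediction for every $d\ge2$, and show that the correlation length exponent is strictly larger than $2/d$. Both results follow from a bound valid on every graph with $m$ edges: the expected number of pivotal edges for a connection event is $O(m^{1/2-\zeta})$, for a universal $\zeta>0$. As a consequence, connection events on arbitrary graphs are noise sensitive as soon as their largest influence tends to zero.
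\end{abstract}

\section{Introduction}

In 1964, Sykes and Essam~\cite{SE} proposed to study the phase transition of percolation through the mean number of clusters per vertex, which plays the role of a free energy. Let $\P_p$ denote Bernoulli bond percolation on $\Z^d$, let $p_c$ be its critical point, and let $|C_0|$ be the number of vertices in the cluster of the origin. The quantity in question is
$$
\kappa(p):=\E_p\big[|C_0|^{-1}\big].
$$
Its behaviour near $p_c$ is described by the specific heat exponent $\alpha$, through the relation $|\kappa'''(p)|\approx|p-p_c|^{-1-\alpha}$. This exponent is predicted to be negative in every dimension, so that $\kappa$ should be twice differentiable at $p_c$; see~\cite[Chapters~4 and~9]{Gri}.

The sign of $\alpha$ has a particular significance. According to a criterion of Harris~\cite{Har}, weak disorder has no effect on a phase transition when $\alpha<0$. The criterion is often phrased as $\nu>2/d$, where $\nu$ is the exponent of the correlation length. The non-strict inequality $\nu\ge2/d$ goes back to Chayes, Chayes, Fisher and Spencer~\cite{CCFS}.

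In the plane, Kesten~\cite[Chapter~9]{Kes} proved that $\kappa$ is twice continuously differentiable, and Kesten and Zhang~\cite{KZ} that $\nu>1$. For general $d$, Aizenman, Kesten and Newman~\cite{AKN} showed that $\kappa$ has one continuous derivative. Power-law bounds at criticality are available for $d\ge11$ through the lace expansion~\cite{HS,FH}, but to our knowledge neither form of the criterion has been established for $3\le d\le10$. In this paper we establish both, in all dimensions.

\begin{theorem}\label{t:kappa}
For every $d\ge2$ the function $\kappa$ is twice differentiable on $(0,1)$, and $\kappa''$ is locally H\"older continuous.
\end{theorem}

For $p<p_c$ the correlation length is defined by $1/\xi(p):=-\lim_{L}\frac1L\log\P_p(0\leftrightarrow Le_1)$. Throughout the paper, $\zeta\in(0,1/2)$ is one and the same universal constant.

\begin{theorem}\label{t:nu}
For every $d\ge2$ there exists $c>0$ such that for all $p\in(p_c-c,p_c)$ we have
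$$
\xi(p)\ge c\,(p_c-p)^{-(2+4\zeta)/d}.
$$
\end{theorem}

Both theorems will be deduced from a statement in which the lattice plays no role. Consider a finite graph, possibly with multiple edges, in which some vertices are designated as \emph{terminals}. Let $G_e$ be the event that the endpoints of the edge $e$ lie in distinct clusters, each of which contains a terminal.

\begin{theorem}\label{t:graph}
For every graph with $m$ edges and $n$ terminals, and every $p\in(0,1)$, we have
$$
\sum_e\P_p(G_e)\le C(p)\,n^{1/2+\zeta}m^{1/2-\zeta},
$$
where $C(p)$ depends only on $p$ and is bounded on compact subsets of $(0,1)$.
\end{theorem}

With $\zeta=0$ this is the estimate at the heart of~\cite{AKN}, and for $n=2$ it is the bound of Moore and Shannon~\cite{MS} on the slope of the reliability of a network. The exponent $1/2$ also appears in the two-ghost inequality of Hutchcroft~\cite{Hut}, which we improve on $\Z^d$ as follows.

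\begin{corollary}\label{c:arm}
For $d\ge2$ and $v\ge1$, the probability that the endpoints of a given edge of $\Z^d$ lie in distinct clusters, both with at least $v$ vertices, is at most $Cv^{-1/2-\zeta}$. The constant is uniform for $p$ in compact subsets of $(0,1)$.
\end{corollary}

\subsection{Influences and noise sensitivity}

The \emph{influence} $\Inf_e(A)$ of an edge on an event $A$ is the probability that changing the state of $e$ changes the outcome of $A$. Let $\omega^\eps$ be obtained from $\omega\sim\P_p$ by resampling each edge with probability $\eps$. A sequence of events is \emph{noise sensitive} if the covariance below tends to zero for every $\eps\in(0,1)$. Benjamini, Kalai and Schramm~\cite{BKS} showed that it suffices for the sum of influences squared to vanish. In the quantitative form due to Keller and Kindler~\cite{KK}, their theorem says that for $p,\eps\in(0,1)$ there are $C,c>0$ such that every event $A$ depending on finitely many edges satisfies
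\begin{equation}\label{eq:KK}
\Cov\big(\Ind_A(\omega),\Ind_A(\omega^\eps)\big)\le C\Big(\sum_e\Inf_e(A)^2\Big)^{c}.
\end{equation}
The usual way to bound this sum is to find an algorithm that determines $A$ while querying each edge with low probability~\cite{BKS,SS}. This requires knowledge of the model at hand. Theorem~\ref{t:graph} shows that for \emph{connection events}, meaning events that two given disjoint sets of vertices are joined by an open path, no such knowledge is needed.

\begin{corollary}\label{c:noise}
Fix $p\in(0,1)$. There exists $C$ such that every connection event $A$ on every finite graph satisfies
$$
\sum_e\Inf_e(A)^2\le C\max_e\Inf_e(A)^{2\zeta}.
$$
In particular, a sequence of connection events is noise sensitive if and only if its largest influence tends to zero.
\end{corollary}

This leads to a form of the conclusion that Harris drew from his criterion. Let $H_L$ be the event that the two ends of the cylinder $\{0,\ldots,L\}\times(\Z/L\Z)^{d-1}$ are connected.

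\begin{corollary}\label{c:quenched}
Let $d\ge2$, and let $\eta=(p_e)$ be i.i.d.\ random variables in $[0,1]$ with $\P(0<p_e<1)>0$. Given $\eta$, open each edge $e$ independently with probability $p_e$. Then there are $C,c>0$ such that $\Var\big(\P(H_L|\eta)\big)\le CL^{-c}$ for all $L\ge3$.
\end{corollary}

\subsection{Outline of the argument}

Our approach has parallels with, and borrows its language from, the study of quenched Voronoi percolation by Ahlberg, de la Riva and Griffiths~\cite{ARG}, which in turn builds on~\cite{AGMT}. In those papers the randomness is split into an environment and a colouring. One inequality relates the fluctuations of the quenched crossing probability to the sum of quenched influences squared. Another bounds these influences by exploring the colouring with the environment frozen. In~\cite{ARG} the two are applied repeatedly, and each round feeds a better estimate into the next.

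Bernoulli percolation comes without an environment, so we shall create one. We remove a small proportion $s$ of the open edges, regard what remains as the environment, and regard the removed edges as the colouring. Given the environment we again have independent percolation, but on a different graph. This is why we have to prove a statement about all graphs.

A pivotal edge touches two large clusters. After the removal these typically retain a volume of order $s^{-2}$. The environment therefore singles out a set of candidates for being pivotal, and by the bound of~\cite{AKN} this set has density $O(s)$. Applying the same bound in the quenched model, to the candidates only, returns exactly the square-root estimate that we started from. Hence any improvement in the density of candidates will be amplified by iteration.

The first improvement comes from the relation between variance and quenched influences, which we read in the direction opposite to~\cite{ARG}. If the square-root estimate were sharp, then most dyadic values of $s$ would contribute a fixed amount to the variance, and there are too many of them.

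Two complications arise. First, the density of candidates is a quantity involving many terminals, so the iteration cannot be closed with $n=2$. Second, we can only show that the two clusters survive the removal for \emph{most} values of $s$, and insisting on a prescribed value costs a logarithmic factor. We shall therefore run one iteration in order to beat all powers of the logarithm, and a second in order to reach a polynomial rate.

\subsection{Poisson networks}

It is convenient to work with a class of models that is closed under conditioning on the environment. A \emph{network} is a finite loopless multigraph with an intensity $\lambda_e>0$ on each edge, and a set $T$ of terminals. We identify $e$ with an interval of length $\lambda_e$, and let $\omega$ be a unit rate Poisson process on the disjoint union of these intervals. An edge is open if it contains a point of $\omega$. We write
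$$
n:=|T|,\qquad\Lambda:=\sum_e\lambda_e,\qquad D:=\sum_e\lambda_e\P(G_e).
$$

\begin{theorem}\label{t:main}
Every network satisfies $D\le4\,n^{1/2+\zeta}\Lambda^{1/2-\zeta}$.
\end{theorem}

Theorem~\ref{t:graph} is the case $\lambda_e=-\log(1-p)$.

\subsection{Related work}

Boppana~\cite{Bop} improved the exponent of Moore and Shannon for series-parallel networks. Cerf~\cite{Cerf} improved the exponent of~\cite{AKN} for a two-arm event defined in terms of distance rather than volume. A recent preprint~\cite{OAI} presents a proof that there is no infinite cluster at criticality on $\Z^3$. That statement yields noise sensitivity of crossings through the algorithm method, but it does not by itself give a rate, and we shall not use it.

Several of our tools are borrowed. Lemma~\ref{l:akn} is the estimate of~\cite{AKN} in Poisson form, and is a close relative of the inequality of O'Donnell and Servedio~\cite{OS} and of the revealment bound in~\cite[Appendix]{ARG}. Random terminals, or ghosts, are used as in~\cite{AB,Hut}. The observation that a variance bounds the total contribution of all noise levels was exploited in the plane by Tassion and Vanneuville~\cite{TV}.

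\subsection{Open problems}

The value of $\zeta$ produced by our proof is extremely small. Critical site percolation on the triangular lattice, with $m^{3/8+o(1)}$ pivotal sites, suggests that the best value is at most $1/8$, and it would be interesting to determine it. We have treated only bond percolation. A version of Corollary~\ref{c:noise} for site percolation without a bound on the degrees would apply directly to Voronoi tessellations. Finally, we do not address the complementary prediction that $\kappa$ fails to be three times differentiable at $p_c$.

\subsection{Outline of the paper}

In Section~\ref{s:explore} we collect the bounds that come from exploration, including the quenched bound which drives the iteration. In Section~\ref{s:stable} we show that large clusters survive the removal of edges. In Section~\ref{s:variance} we relate the variance to the quenched influences, and in Section~\ref{s:first} we use this to obtain a first improvement on the square-root bound. The iteration is carried out in Section~\ref{s:iterate}, which completes the proof of Theorem~\ref{t:main}. The remaining results are deduced in Section~\ref{s:lattice}.

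\section{Bounds from exploration}\label{s:explore}

In this section we fix notation and record three estimates. Until Section~\ref{s:lattice}, the letters $C$ and $c$ denote universal positive constants that may change from line to line. For $r>0$ let
$$
\Lambda_r:=\Lambda+r^2n\qquad\text{and}\qquad\Theta(r):=\sup\frac{rD}{\Lambda_r},
$$
where the supremum is over all networks. Thus $D\le\Theta(r)(rn+\Lambda/r)$. This bound is linear in $n$ and $\Lambda$, so it may be averaged over random networks.

We give the points of $\omega$ independent uniform labels in $[0,1]$, and let $\omega_s$ consist of the points with label greater than $s$. The \emph{weight} of a vertex is $w(x):=\sum_{e\ni x}\lambda_e$, and that of a set of vertices is the sum of their weights. The total weight is $2\Lambda$. For $u\in[1,\infty]$ a cluster is \emph{$u$-large} if it contains a terminal or has weight at least $u$. We let $G_e^u(s)$ be the event that the endpoints of $e$ lie in distinct $u$-large clusters of $\omega_s$. In particular, $G_e=G_e^\infty(0)$.

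To \emph{explore} from a set of vertices is to scan, at unit speed and one after the other, the intervals of the edges that touch the vertices discovered so far. The order is given by a fixed rule, and no interval is scanned twice. The endpoints of an edge are discovered if it turns out to be open. Once nothing remains to be scanned, we continue with an independent Poisson process. The number $N_t$ of points found by time $t$ is then a standard Poisson process. The time needed to explore a cluster is the total length of the edges touching it, which is at most its weight.

Our starting point is the following lemma, which we prove in the appendix.

\begin{lemma}\label{l:akn}
For every $r>0$ we have $\Theta(r)\le1$.
\end{lemma}

The next lemma turns a bound on $\Theta$ into a bound on the density of candidates.

\begin{lemma}\label{l:arm}
For $1\le\rho\le r$ and $s\in[0,1/2]$ we have
$$
\sum_e\lambda_e\P\big(G_e^{\rho^2}(s)\big)\le18\,\Theta(\rho)\,\frac{\Lambda_r}{\rho}.
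$$
\end{lemma}

\begin{proof}
Make each vertex $x$ an additional terminal with probability $1-e^{-w(x)/\rho^2}$, independently. The expected number of terminals is then at most $n+2\Lambda/\rho^2$. Given $G_e^{\rho^2}(s)$, both clusters contain a terminal with probability at least $(1-1/e)^2\ge1/3$. Since $\omega_s$ is the configuration of a network with intensities $(1-s)\lambda_e$, we obtain
$$
\frac{1-s}{3}\sum_e\lambda_e\P\big(G_e^{\rho^2}(s)\big)\le\Theta(\rho)\Big(\rho n+\frac{3\Lambda}{\rho}\Big)\le3\,\Theta(\rho)\frac{\Lambda_r}{\rho},
$$
as required.
\end{proof}

Our last lemma bounds the influences of the candidates with the environment frozen.

\begin{lemma}\label{l:quenched}
Let $r,b>0$ and $s\in(0,1)$. Let $(R_e)$ be events determined by $\omega_s$ and its labels, and suppose that $\sum_e\lambda_e\P(R_e)\le b^2s\Lambda_r$. Then
$$
\sum_e\lambda_e\P(G_e\cap R_e)\le2b\,\Theta(bsr)\,\frac{\Lambda_r}{r}.
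$$
\end{lemma}

\begin{proof}
Condition on $\omega_s$ and its labels, and call $e$ a candidate if $R_e$ occurs. Condition also on the points of $\omega\setminus\omega_s$ that lie on the other edges. Contract all edges now known to be open, and delete loops and non-candidates. A contracted vertex is a terminal if it contains one.

The points not yet revealed form a network with intensities $s\lambda_e$ and at most $n$ terminals. For a candidate that remains, $G_e$ is the corresponding event in this network. For a candidate that was contracted or became a loop, $G_e$ fails. Applying the definition of $\Theta(r')$ and taking expectations gives
$$
s\sum_e\lambda_e\P(G_e\cap R_e)\le\Theta(r')\Big(r'n+\frac{b^2s^2\Lambda_r}{r'}\Big).
$$
We take $r'=bsr$ and use that $rn\le\Lambda_r/r$.
\end{proof}

\section{Stability of large clusters}\label{s:stable}

In this section we show that, for most $\rho$, the two clusters at a pivotal edge retain weight $\rho^2$ when a proportion $\eps/\rho$ of the points is removed. Being pivotal is a rare event, and conditioning on it could make the clusters fragile. The point is that the cost of the conditioning has to be shared between the scales.

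\begin{proposition}\label{p:stable}
Let $u\in[1,\infty]$ and $\eps\in(0,1/2]$, and set $D^u:=\sum_e\lambda_e\P(G_e^u(0))$. Suppose that $\rho_1\ge1$, that $\rho_{k+1}\ge2\rho_k$ for $k<K$, and that $\rho_K^2\le u$. Then
$$
\sum_{k=1}^K\sum_e\lambda_e\P\Big(G_e^u(0)\setminus G_e^{\rho_k^2}(\eps/\rho_k)\Big)\le34\,\eps D^u\Big(K+\log\frac{\Lambda}{D^u}\Big),
$$
where the right-hand side is zero if $D^u=0$. The same holds if the weights are replaced by any larger weights.
\end{proposition}

\begin{proof}
Fix an edge $e$ with endpoints $x$ and $y$, and condition on the vertex set $C_y$ of the cluster of $y$ in $\omega$. Let $B$ be the event that $C_y$ is $u$-large and does not contain $x$, and suppose that $B$ occurs. The points on the edges that do not touch $C_y$ still form a Poisson process. Let $A$ be the increasing event that the cluster of $x$ in this process is $u$-large, so that $G_e^u(0)=A\cap B$. Let $X_k$ be the event that the cluster of $x$ in $\omega_{\eps/\rho_k}$ is not $\rho_k^2$-large.

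\begin{claim}
If $\pi:=\P(A|C_y)>0$, then $\sum_k\P(X_k|A,C_y)\le17\eps\big(K+\log(1/\pi)\big)$.
\end{claim}

\begin{proof}[Proof of claim]
We work in the graph with $C_y$ removed, and drop $C_y$ from the notation. Fix $k$, and write $s=\eps/\rho_k$ and $v=\rho_k^2$. Explore $\omega_s$ from $x$. Let $\omega'$ agree with $\omega_s$ on the part scanned up to time $v$, and with $\omega$ elsewhere. Since $\omega'\subseteq\omega$, the event $\{\omega'\in A\}$ is contained in $\{\omega\in A\}$.

Moreover, $X_k$ fails when $\omega'\in A$. Indeed, if the exploration lasts until time $v$, then the cluster of $x$ in $\omega_s$ has weight at least $v$. Otherwise it coincides with the cluster of $x$ in $\omega'$, which is $u$-large. Hence
$$
\P(X_k|A)\le1-\P(\omega'\in A)/\pi.
$$

Let $(N_t)$ count the points found when exploring $\omega$ from $x$. The law of $\omega'$ is obtained from that of $\omega$ by lowering the rate of this process to $1-s$ up to time $v$. Therefore $\P(\omega'\in A)=\E[Z\Ind_A]$, where $Z:=(1-s)^{N_v}e^{sv}$. As $s\le1/2$, we have
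$$
\log Z\ge(N_v-v)\log(1-s)-s^2v\qquad\text{and}\qquad|\log(1-s)|\le2s.
$$
Set $m_k:=\E[N_{\rho_k^2}-\rho_k^2\,|A]$. Since $Z\ge1+\log Z$, we obtain
\begin{equation}\label{eq:mk}
\P(X_k|A)\le2\eps\,\frac{\max\{m_k,0\}}{\rho_k}+\eps^2.
\end{equation}

It remains to sum over $k$. Let
$$
Y:=\sum_{k:\,m_k>0}\frac{N_{\rho_k^2}-\rho_k^2}{\rho_k}=\int_0^\infty g(t)\,d(N_t-t).
$$
With $\rho_0:=0$, the deterministic function $g$ satisfies $0\le g\le2/\rho_j$ on $(\rho_{j-1}^2,\rho_j^2]$, and it vanishes beyond $\rho_K^2$. Thus $g\le2$ and $\int g^2\le4K$, so that
$$
\log\E[e^Y]=\int(e^g-1-g)\le2\int g^2\le8K.
$$
Jensen's inequality now gives $\E[Y|A]\le\log\E[e^Y|A]\le8K+\log(1/\pi)$. Together with~\eqref{eq:mk} this proves the claim.
\end{proof}

Write $q_e:=\P(G_e^u(0))=\E[\pi\Ind_B]$. Averaging the claim over $C_y$, and using the concavity of $z\log(1/z)$, we find that
$$
\sum_k\P\big(G_e^u(0)\cap X_k\big)\le17\eps\,q_e\big(K+\log(1/q_e)\big).
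$$
The same bound holds with $x$ and $y$ interchanged. Distinct clusters remain distinct when points are removed, so these two bounds account for all ways in which $G_e^{\rho_k^2}(\eps/\rho_k)$ can fail. A second use of concavity gives $\sum_e\lambda_eq_e\log(1/q_e)\le D^u\log(\Lambda/D^u)$, and the stated inequality follows. All that we used about the weights is that they bound the exploration time from above.
\end{proof}

We shall apply the proposition in two ways. For the first, let
$$
\eps_0:=10^{-4},\qquad s_k:=\eps_02^{-k},\qquad\K_r:=\big\{k\in\Z:r^{1/4}\le2^k\le r^{1/2}\big\}.
$$
Note that $|\K_r|\ge\frac14\log r$ for $r\ge r_0:=e^{10}$. We call a network \emph{$r$-heavy} if $D\ge\Lambda_r/r^2$. Networks that are not $r$-heavy contribute at most $1/r$ to the supremum defining $\Theta(r)$. We call $k$ \emph{stable} if
\begin{equation}\label{eq:stable}
\sum_e\lambda_e\P\big(G_e\cap G_e^{4^k}(s)\big)\ge\frac D2\qquad\text{for all }s\in[0,s_k].
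\end{equation}

\begin{corollary}\label{c:stable}
If $r\ge r_0$ and the network is $r$-heavy, then at least half of the elements of $\K_r$ are stable.
\end{corollary}

\begin{proof}
The sum in~\eqref{eq:stable} is non-increasing in $s$, so it suffices to consider $s=s_k$. We apply Proposition~\ref{p:stable} with $u=\infty$, $\eps=\eps_0$ and the scales $2^k$, $k\in\K_r$. Since $\log(\Lambda/D)\le2\log r\le8|\K_r|$, the resulting bound is at most $306\eps_0D|\K_r|<D|\K_r|/4$. Each $k$ that is not stable contributes more than $D/2$.
\end{proof}

\begin{corollary}\label{c:flux}
Let $\rho\ge1$ and $0<\sigma\le1/(4\rho)$, and set $D_\sigma:=\sum_e\lambda_e\P(G_e^{\rho^2}(\sigma))$. Then
$$
\sum_e\lambda_e\P\Big(G_e^{\rho^2}(\sigma)\setminus G_e^{\rho^2}(2\sigma)\Big)\le68\,\sigma\rho\,D_\sigma\Big(1+\log\frac{\Lambda}{D_\sigma}\Big).
$$
\end{corollary}

\begin{proof}
The configuration $\omega_{2\sigma}$ arises from $\omega_\sigma$ by removing each point with probability $\sigma/(1-\sigma)$. We apply Proposition~\ref{p:stable} to the network with intensities $(1-\sigma)\lambda_e$ and the original weights, taking $K=1$, $u=\rho^2$ and $\eps=\rho\sigma/(1-\sigma)$.
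\end{proof}

\section{Variance and the sum of influences squared}\label{s:variance}

In this section we gain a logarithmic factor over Lemma~\ref{l:akn}, provided that no cluster tends to contain many terminals. Let $\Pi$ be the number of ordered pairs of distinct terminals that are connected in $\omega$.

\begin{proposition}\label{p:log}
For every network and every $r\ge r_0$ we have
$$
D\le\frac{\Lambda_r}{r^2}+C\Big(\frac{\Lambda_r\,\E[\Pi]}{\log r}\Big)^{1/2}.
$$
\end{proposition}

Let $F$ be the number of clusters of $\omega$ that contain a terminal. The proposition will follow by estimating the variance of $F$ from both sides. We begin with the upper bound.

\begin{lemma}\label{l:var}
We have $\Var(F)\le\E[\Pi]$.
\end{lemma}

\begin{proof}
For $x\in T$ let $C_x$ be the vertex set of its cluster, and let $n_x:=|C_x\cap T|$. Then $F=\sum_{x\in T}1/n_x$. For a fixed set $S$ of vertices, let $F_S$ be the number of clusters containing a terminal once $S$ has been deleted from the graph. Every cluster with a terminal outside $S$ contains at least one of these, so $F_S\ge F-|S\cap T|$.

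Conditioning on $C_x=S$ does not affect the edges that avoid $S$. Hence $\E[F|C_x=S]=1+\E[F_S]$. It follows that $X:=\E[F|C_x]-\E[F]$ has mean zero and satisfies $X\ge1-n_x$. Consequently,
$$
\Cov(F,1/n_x)=\E[X/n_x]=\E\big[-X(1-1/n_x)\big]\le\E[n_x-1].
$$
Summing over $x\in T$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:log}]
Adding a point to $e$ lowers $F$ by $\Ind_{G_e}$. As $s$ decreases from $1$ to $0$, points appear on $e$ at rate $\lambda_e$, and each of them makes the martingale $\E[F|\omega_s]$ jump by $-\P(G_e|\omega_s)$. Taking the expected quadratic variation gives the standard identity (see e.g.~\cite{LP})
\begin{equation}\label{eq:ES}
\Var(F)=\int_0^1\sum_e\lambda_e\,\E\big[\P(G_e|\omega_s)^2\big]\,ds.
\end{equation}
This is our counterpart of the variance--influence relation in~\cite{AGMT,ARG}.

We may assume that the network is $r$-heavy. Let $k\in\K_r$ be stable and let $s\in[s_k/2,s_k]$. The event $G_e^{4^k}(s)$ is determined by $\omega_s$. Hence~\eqref{eq:stable}, the Cauchy--Schwarz inequality and Lemmas~\ref{l:akn} and~\ref{l:arm} give
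$$
\frac{D^2}{4}\le\Big(\sum_e\lambda_e\E\big[\P(G_e|\omega_s)^2\big]\Big)\cdot18\,\Lambda_r2^{-k}.
$$
The interval $[s_k/2,s_k]$ has length $\eps_02^{-k}/2$, so it contributes at least $cD^2/\Lambda_r$ to~\eqref{eq:ES}. These intervals have disjoint interiors, and by Corollary~\ref{c:stable} at least $\frac18\log r$ of them correspond to a stable $k$. Thus $\Var(F)\ge cD^2(\log r)/\Lambda_r$, and Lemma~\ref{l:var} completes the proof.
\end{proof}

\section{A first improvement}\label{s:first}

In this section we remove the restriction on the number of terminals per cluster, at the price of losing the rate.

\begin{proposition}\label{p:first}
We have $\Theta(r)\to0$ as $r\to\infty$.
\end{proposition}

We shall look for a stable scale at which the candidates are sparse. Edges between two very large clusters are rare by Lemma~\ref{l:akn}, and edges between two clusters of moderate size are rare by Proposition~\ref{p:log}. Edges between a moderate cluster and a very large one can be common, but only at a small proportion of the scales.

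\begin{proof}
Fix $M\ge4$, let $r$ be large in terms of $M$, and consider an $r$-heavy network. Attach to each vertex $x$ an independent Poisson process of rate $w(x)$ on $(0,\infty)$. We call its points \emph{ghosts}, and their positions \emph{levels}. The level of a cluster is zero if it contains a terminal, and is otherwise the least level of a ghost in it.

Let $k\in\K_r$ and $s\in[s_k/2,s_k]$, and write $\rho=2^k$ and $h=\rho^{-2}$. If two clusters both have level at most $h$, then at least one of the following holds:
\begin{enumerate}
\item both levels are at most $h/M$;
\item both levels lie in $(h/M^2,h]$;
\item one level lies in $(h/M,h]$ and the other is at most $h/M^2$.
\end{enumerate}
Let $Q_i=Q_i(k,s)$ be the sum over $e$ of $\lambda_e$ times the probability that the endpoints of $e$ lie in distinct clusters of $\omega_s$ satisfying the $i$th condition. Two given $\rho^2$-large clusters both have level at most $h$ with probability at least $1/3$, so
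\begin{equation}\label{eq:Q}
\sum_e\lambda_e\P\big(G_e^{\rho^2}(s)\big)\le3(Q_1+Q_2+Q_3).
\end{equation}

\emph{Case 1: two very large clusters.} Add to $T$ all vertices with a ghost of level at most $h/M$, and apply Lemma~\ref{l:akn} with parameter $\rho\sqrt M$. This gives
$$
(1-s)Q_1\le\rho\sqrt M\Big(n+\frac{2h\Lambda}{M}\Big)+\frac{\Lambda}{\rho\sqrt M}\le\frac{3\Lambda_r}{\rho\sqrt M},
$$
where we have used that $\rho^2M\le r^2$.

\emph{Case 2: two moderate clusters.} Condition on the ghosts and on the union $H$ of the clusters of $\omega_s$ of level at most $h/M^2$. Outside $H$ we have a network with intensities $(1-s)\lambda_e$, and as its terminals we take the vertices with a ghost of level at most $h$. Marking the quantities of this network with a prime, we have $(1-s)Q_2=\E[D']$ and
$$
\E[\Lambda'_\rho]\le\Lambda+2\rho^2h\Lambda=3\Lambda.
$$
A cluster $S$ of $\omega_s$ lies outside $H$ only if it has no ghost of level at most $h/M^2$. Averaging over the ghosts first, and summing over the clusters, we get
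$$
\E[\Pi']\le\E\sum_S\big(hw(S)\big)^2e^{-hw(S)/M^2}\le\frac{M^2h}{e}\cdot2\Lambda\le M^2h\Lambda.
$$
Proposition~\ref{p:log} with parameter $\rho\ge r^{1/4}$, followed by the Cauchy--Schwarz inequality, shows that
$$
Q_2\le\frac{6\Lambda}{\rho^2}+\frac{CM\Lambda}{\rho\sqrt{\log\rho}}\le\frac{\Lambda_r}{\rho\sqrt M}
$$
when $r$ is large.

\emph{Case 3: one of each.} Let $s$ decrease from $s_k$ to $s_k/2$. The integral $I_k:=\int_{s_k/2}^{s_k}Q_3(k,s)\,ds$ is the expected number of times that a new point merges two clusters satisfying the third condition. We charge each such merger to the lowest ghost of the cluster whose level lies in $(h/M,h]$. No ghost is charged twice for the same $k$.

If a ghost at $x$ is charged, then the following event $J_k(x)$ occurs: the cluster of $x$ has level greater than $4^{-k}/M$ in $\omega_{s_k}$, and level at most $4^{-k}/M^2$ in $\omega_{s_k/2}$. This event is independent of the ghosts with levels in $(h/M,h]$. Therefore
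$$
4^kI_k\le\sum_xw(x)\,\P(J_k(x)).
$$
The level of the cluster of $x$ can only decrease as points are added. So if $J_k(x)$ and $J_{k'}(x)$ both occur, with $k<k'$, then $4^{-k'}/M<4^{-k}/M^2$. That is, $k'-k>\log_4M$. For large $r$ it follows that $J_k(x)$ occurs for at most $2|\K_r|/\log_4M$ values of $k\in\K_r$, and hence that
$$
\sum_{k\in\K_r}4^kI_k\le\frac{4\Lambda|\K_r|}{\log_4M}.
$$
By Corollary~\ref{c:stable} there is a stable $k$ with $4^kI_k\le8\Lambda/\log_4M$. For this $k$ there is an $s\in[s_k/2,s_k]$ with $Q_3\le C\Lambda/(\rho\log M)$.

Fix these values of $k$ and $s$. Since $s\ge\eps_0/(2\rho)$, the three cases show that~\eqref{eq:Q} is at most $b^2s\Lambda_r$, where $b^2=C/\log M$. We apply Lemma~\ref{l:quenched} with $R_e=G_e^{\rho^2}(s)$. By~\eqref{eq:stable} and Lemma~\ref{l:akn} we obtain $D/2\le2b\Lambda_r/r$. Thus $\Theta(r)\le\max\{1/r,4b\}$ for all large $r$, and we let $M\to\infty$.
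\end{proof}

\section{Bootstrapping the rate of decay}\label{s:iterate}

We now feed Proposition~\ref{p:first} back into Lemmas~\ref{l:arm} and~\ref{l:quenched}. For $r\ge1$ let
$$
\Phi(r):=\max\Big\{\frac1r,\ \sup_{r'\ge r}\Theta(r')\Big\}.
$$
This function is non-increasing, is bounded by $1$, and tends to zero. The first iteration takes long steps, which leaves room to choose a stable scale.

\begin{proposition}\label{p:second}
We have $\liminf_{\rho\to\infty}\Phi(\rho)(\log\rho)^3=0$.
\end{proposition}

\begin{proof}
Let $r$ be large, consider an $r$-heavy network, and let $k\in\K_r$ be stable. By Lemma~\ref{l:arm}, the events $R_e=G_e^{4^k}(s_k)$ satisfy the hypothesis of Lemma~\ref{l:quenched} with $s=s_k$ and $b^2=18\,\Phi(r^{1/4})/\eps_0$. Since $\Phi(r^{1/4})\ge r^{-1/4}$ and $s_k\ge\eps_0r^{-1/2}$, we have $bs_kr\ge cr^{3/8}\ge r^{1/4}$. Together with~\eqref{eq:stable}, the lemma gives
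$$
\frac D2\le2b\,\Phi(r^{1/4})\frac{\Lambda_r}{r}.
$$
As also $1/r\le\Phi(r^{1/4})^{3/2}$, we conclude that there is a constant $C_0\ge1$ such that
$$
\Phi(r)\le C_0\,\Phi(r^{1/4})^{3/2}\qquad\text{for all large }r.
$$
By Proposition~\ref{p:first} we may choose a large $r_1$ with $C_0^2\Phi(r_1)\le1/2$. The numbers $y_j:=C_0^2\Phi(r_1^{4^j})$ satisfy $y_{j+1}\le y_j^{3/2}$, and so $y_j\le2^{-(3/2)^j}$. Since $(\log r_1^{4^j})^3$ grows only exponentially in $j$, the result follows.
\end{proof}

The second iteration takes steps of bounded length. We can no longer count on finding a stable scale, and shall instead sort the pivotal edges according to when their clusters cease to be large.

\begin{proposition}\label{p:third}
For all sufficiently large $\rho$ and all $r\ge\rho^3$ we have
$$
\Theta(r)\le C(\log\rho)^{3/2}\,\Phi(\rho)^{1/2}\,\Phi(r/\rho^3).
$$
\end{proposition}

\begin{proof}
Let $u:=\rho^2$ and $\sigma_j:=2^j/(16u)$, and let $J$ be the largest integer for which $\sigma_J\le1/(4\rho)$. Then $\sigma_J>1/(8\rho)$ and $J\le\log_2(4\rho)$. Define
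$$
R_e^j:=G_e^u(\sigma_j)\setminus G_e^u(\sigma_{j+1})\quad\text{for }0\le j<J,\qquad R_e^J:=G_e^u(\sigma_J).
$$
Let $R_e^*$ be the event that, in $\omega_{\sigma_0}$, the cluster of some endpoint of $e$ has weight less than $u$ and yet contains at least $3u$ points.

On $G_e$, each endpoint of $e$ is joined to a terminal by a self-avoiding open path. Without looking at the labels, select one point on each of the first $\lceil3u\rceil$ edges of each path, or on all of its edges if the path is shorter. At most $8u$ points are selected, so with probability at least $1/2$ they all belong to $\omega_{\sigma_0}$. In that case $G_e^u(\sigma_0)$ or $R_e^*$ occurs. Since $G_e^u(\sigma_0)\subseteq\bigcup_jR_e^j$, we obtain
\begin{equation}\label{eq:split}
\frac D2\le\sum_e\lambda_e\P(G_e\cap R_e^*)+\sum_{j=0}^J\sum_e\lambda_e\P(G_e\cap R_e^j).
\end{equation}

We next check that each of these $J+2$ families is sparse. By Lemma~\ref{l:arm}, for every $j\le J$ we have
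$$
D_{\sigma_j}\le\bar D:=18\,\Phi(\rho)\Lambda_r/\rho.
$$
In particular, $\sum_e\lambda_e\P(R_e^J)\le144\,\Phi(\rho)\sigma_J\Lambda_r$. For $j<J$ we use Corollary~\ref{c:flux}. The function $z(1+\log(\Lambda_r/z))$ is increasing on $(0,\Lambda_r]$, and $\rho^{-2}\Lambda_r\le\bar D\le\Lambda_r$. Hence
$$
\sum_e\lambda_e\P(R_e^j)\le68\,\sigma_j\rho\,\bar D\,(1+2\log\rho)\le C\,\Phi(\rho)(\log\rho)\,\sigma_j\Lambda_r.
$$
Finally, on $R_e^*$ one of two explorations finds at least $3u$ points before time $u$. The Chernoff bound for the Poisson distribution gives $\P(R_e^*)\le2e^{-u}$, which is at most $\Phi(\rho)\sigma_0$ for large $\rho$.

The event $R_e^j$ is determined by $\omega_{\sigma_j}$ and its labels, and $R_e^*$ by $\omega_{\sigma_0}$. So Lemma~\ref{l:quenched} applies to every family in~\eqref{eq:split}, with $b^2=C\,\Phi(\rho)\log\rho\ge1/\rho$. For large $\rho$ we have $b\sigma_jr\ge r/\rho^3$, and therefore
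$$
\frac D2\le(J+2)\cdot2b\,\Phi(r/\rho^3)\,\frac{\Lambda_r}{r},
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:second} we may fix a large $\rho$ for which the factor $C(\log\rho)^{3/2}\Phi(\rho)^{1/2}$ in Proposition~\ref{p:third} is at most $1/2$. Since also $1/r\le\rho^{-3}\Phi(r/\rho^3)$, we obtain $\Phi(r)\le\frac12\Phi(r/\rho^3)$ for all $r\ge\rho^3$. By induction,
$$
\Theta(r)\le2r^{-2\zeta}\quad\text{for all }r\ge1,\qquad\text{where }\zeta:=\frac{\log2}{6\log\rho}.
$$
If $\Lambda\ge n\ge1$, we take $r=\sqrt{\Lambda/n}$ and find that $D\le4\sqrt{n\Lambda}\,(n/\Lambda)^{\zeta}$. If $\Lambda<n$ the theorem follows from $D\le\Lambda$, and if $n=0$ then $D=0$.
\end{proof}

\section{Consequences for Bernoulli percolation}\label{s:lattice}

In this section we deduce the remaining results from Theorem~\ref{t:graph}. Constants may now depend on $d$, and on a compact subset of $(0,1)$ to which $p$ is confined.

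\subsection{The number of clusters per vertex}

Let $h\in(0,1]$. Consider percolation in a box with $V$ vertices, and make each vertex a terminal with probability $1-e^{-h}$, independently. Theorem~\ref{t:graph} and Jensen's inequality give
\begin{equation}\label{eq:box}
\sum_e\P_p(G_e)\le Ch^{1/2+\zeta}V.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{c:arm}]
Take $h=1/v$, and let $e$ be at distance greater than $v$ from the boundary of the box. If the event of the corollary occurs at $e$, then the endpoints lie in distinct clusters of the box, each with at least $v$ vertices. In that case $G_e$ occurs with conditional probability at least $1/3$. We sum over such $e$, use~\eqref{eq:box}, and let the box grow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:kappa}]
Define
$$
\kappa_h(p):=\E_p\bigg[\frac{1-e^{-h|C_0|}}{|C_0|}\bigg]\qquad\text{and}\qquad g_h:=\kappa_h-\kappa_{h/2}.
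$$
Since $0\le\kappa_h\le h$, we have
\begin{equation}\label{eq:series}
\kappa=(\kappa-\kappa_1)+\sum_{j\ge0}g_{2^{-j}}.
\end{equation}
We shall bound the first and third derivatives of $g_h$, and interpolate.

Let $F$ be the number of clusters of the box that contain a terminal. Then $\E_p[F]/V\to\kappa_h(p)$ as the box grows, because a vertex in a cluster of size $k$ contributes $(1-e^{-hk})/k\le1/k$ to the mean. By Russo's formula, $\frac{d}{dp}\E_p[F]=-(1-p)^{-1}\sum_e\P_p(G_e)$. So~\eqref{eq:box} shows that $\kappa_h$, and hence $g_h$, is Lipschitz with constant $Ch^{1/2+\zeta}$.

Next, write
$$
g_h(p)=\sum_S\varphi(|S|)\,p^{a(S)}(1-p)^{b(S)},\qquad\varphi(k):=\frac{e^{-hk/2}-e^{-hk}}{k}\le\frac h2e^{-hk/2}.
$$
Here $S$ ranges over the finite connected subgraphs containing the origin, and has $|S|$ vertices, $a(S)$ edges and $b(S)$ further edges touching it. Note that $a(S)+b(S)\le2d|S|$. If $z=p+iy$ with $p\in[\delta,1-\delta]$ and $y^2\le\delta^2h/(4d)$, then
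$$
|z|^{a(S)}|1-z|^{b(S)}\le p^{a(S)}(1-p)^{b(S)}e^{dy^2|S|/\delta^2}\le p^{a(S)}(1-p)^{b(S)}e^{h|S|/4}.
$$
The series therefore converges uniformly in this region, to an analytic function bounded by $h$. Cauchy's estimate on discs of radius $c\sqrt h$ gives $|g_h'''|\le Ch^{-1/2}$ on $[2\delta,1-2\delta]$. The same argument shows that $\kappa-\kappa_1=\E_p[e^{-|C_0|}/|C_0|]$ is analytic on $(0,1)$.

By Taylor's formula for $g_h'$, on $[3\delta,1-3\delta]$ we have for $0<t\le\delta$ that
$$
|g_h''|\le Ch^{1/2+\zeta}/t+Ct\,h^{-1/2}.
$$
Taking $t=\delta h^{(1+\zeta)/2}$ gives $|g_h''|\le Ch^{\zeta/2}$. Hence~\eqref{eq:series} may be differentiated twice term by term. Moreover,
$$
\sum_{j\ge0}\big|g_{2^{-j}}''(p)-g_{2^{-j}}''(q)\big|\le C\sum_{j\ge0}\min\big\{2^{-j\zeta/2},\,2^{j/2}|p-q|\big\}\le C|p-q|^{\zeta/(1+\zeta)},
$$
which completes the proof.
\end{proof}

\subsection{The correlation length and noise sensitivity}

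Let $A$ be a connection event on a finite graph, and let $E'$ be any set of edges. Contract each of the two sets to be connected to a terminal. Then $G_e$ is the event that $e$ is closed and pivotal, so $\P_p(G_e)=(1-p)\Inf_e(A)$. Conditioning on the edges outside $E'$ amounts to contracting some edges and deleting others. Theorem~\ref{t:graph} with $n\le2$ therefore gives
\begin{equation}\label{eq:subset}
\sum_{e\in E'}\Inf_e(A)\le C|E'|^{1/2-\zeta}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:nu}]
Let $A_L$ be the event that $[-L,L]^d$ is connected to the boundary of $[-3L,3L]^d$. We use two classical facts. The first is that $\P_{p_c}(A_L)\ge c_d>0$ for all $L\ge1$, which follows from the finite-size criterion in~\cite[Theorem~5.1]{Kes}. The second is that $\P_p(0\leftrightarrow x)\le e^{-\|x\|_\infty/\xi(p)}$ for $p<p_c$; see~\cite[Section~6.2]{Gri}.

By Russo's formula and~\eqref{eq:subset}, the derivative of $\P_p(A_L)$ is at most $CL^{d(1/2-\zeta)}$. So for $L=\lfloor c(p_c-p)^{-2/(d-2d\zeta)}\rfloor$, with $c$ small and $p$ close to $p_c$, we have
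$$
c_d/2\le\P_p(A_L)\le CL^{2d}e^{-2L/\xi(p)}.
$$
It follows that $\xi(p)\ge cL/\log L$. The logarithm may be absorbed, since $2/(1-2\zeta)>2+4\zeta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:noise}]
Let $\delta$ be the largest influence. By~\eqref{eq:subset}, the $k$th largest influence is at most $Ck^{-1/2-\zeta}$. Hence
$$
\sum_e\Inf_e(A)^2\le\sum_{k\ge1}\min\big\{\delta^2,Ck^{-1-2\zeta}\big\}\le C\delta^{4\zeta/(1+2\zeta)}\le C\delta^{2\zeta}.
$$
If $\delta\to0$, then noise sensitivity follows from~\eqref{eq:KK}. Conversely, for an increasing event the first level of the Fourier expansion shows that the covariance in~\eqref{eq:KK} is at least $(1-\eps)p(1-p)\delta^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:quenched}]
Let $p:=\E[p_e]$. Two configurations sampled independently given $\eta$ have the same joint law as $(\omega,\omega^\eps)$ under $\P_p$, where
$$
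\eps=1-\frac{\Var(p_e)}{p(1-p)}>0.
$$
So $\Var(\P(H_L|\eta))$ equals the covariance in~\eqref{eq:KK}, and it vanishes if $\eps=1$. Each edge of the cylinder has $L^{d-1}$ translates with the same influence. By~\eqref{eq:subset}, all influences are thus at most $CL^{-(d-1)/2}$. The result now follows from Corollary~\ref{c:noise} and~\eqref{eq:KK}.
\end{proof}

\appendix
\section{The square-root bound}

For completeness we include a short proof of Lemma~\ref{l:akn}, following the cluster-counting idea of~\cite{AKN}.

\begin{proof}[Proof of Lemma~\ref{l:akn}]
For a set $S$ of vertices, let $\ell(S)$ be the total length of the edges touching $S$, and let $N(S)$ be the number of points on them. Let $U$ be the union of the clusters that contain a terminal. An edge touching $U$ touches exactly one of these clusters unless $G_e$ occurs, in which case it touches two and carries no point. Summing over these clusters $S$, we get
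$$
\sum_S\big(\ell(S)-N(S)\big)=\ell(U)-N(U)+\sum_e\lambda_e\Ind_{G_e}.
$$
Exploring from $T$, optional stopping shows that $\ell(U)-N(U)$ has mean zero.

Order the terminals. Let $S_i$ be the cluster of the $i$th, and let $B_i$ be the event that $S_i$ contains no earlier terminal. Then
$$
D=\sum_{i=1}^n\E\big[(\ell(S_i)-N(S_i))\Ind_{B_i}\big].
$$
For $\theta>0$ the process $\exp(t(1-e^{-\theta})-\theta N_t)$ is a martingale, and $1-e^{-\theta}\ge\theta-\theta^2/2$. Exploring from the $i$th terminal, we deduce that
$$
Y_i:=\theta\big(\ell(S_i)-N(S_i)\big)-\frac{\theta^2}{2}\ell(S_i)
$$
satisfies $\E[Y_i\Ind_{B_i}]\le\E[e^{Y_i}]\le1$. Since $\sum_i\ell(S_i)\Ind_{B_i}\le2\Lambda$, summing over $i$ gives $\theta D\le n+\theta^2\Lambda$. It remains to take $\theta=1/r$.
\end{proof}

\end{document}
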